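\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Mixing of Gibbs splitting processes on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a splitting process, the edges of a weighted graph ring at random times, and the particles on a ringing edge are redistributed according to their conditional equilibrium law. We consider general Gibbs equilibria with boundedly many particles per vertex, allowing several particle types, site disorder and interactions. At high temperature and positive density, on every connected weighted graph, we show that the spectral gap and the log-Sobolev constant have the same order as the spectral gap $1/\trel$ of one random walk. The mixing time on $n$ vertices is therefore $O(\trel\log n)$. At every temperature and density, we show that the mean-field Dirichlet form is at most a constant times $\trel$ times the Dirichlet form on the graph. For high-temperature Kawasaki dynamics on random regular graphs this gives mixing in $\Theta(n\log n)$ steps, as predicted by Bauerschmidt, Bodineau and Dagallier. The proofs use a random colouring of the vertices under which the particles on white vertices do not interact.
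\end{abstract}

\section{Introduction}
Many models of wealth exchange, heat conduction and phase segregation share one mechanism. Particles sit on the vertices of a network, and at random times two neighbours pool their particles and divide them again. The reshuffling models of econophysics \cite{DY}, the exclusion process and Kawasaki dynamics for the Ising model are all of this kind.

A central question about such systems is whether the network affects their mixing only through the behaviour of random walks on it. Pymar and Rivera \cite{PR} obtained a bound of this type for beta-binomial splitting on any weighted graph, in terms of the meeting time of two walks. Their argument starts from an exact identity for the beta-binomial law, which allows one particle to be marked without changing the motion of the others. The sharper bounds known on general graphs also use special structure, such as duality, exchangeability or a product equilibrium. A generic interaction between the particles, however weak, destroys this structure.

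Here we show that it is not needed when vertices have bounded capacity. For any high-temperature Gibbs equilibrium at positive density, and any graph with any edge weights, the splitting process relaxes at the rate of a single random walk, up to a constant that does not depend on the graph. This extends the diffusive estimates of Lu and Yau \cite{LY} and Yau \cite{Yau} from lattice boxes to all graphs.

Our main tool is a colouring process. It reveals the particles on some of the vertices, coloured black, in such a way that the conditional law of the rest gradually loses its interaction. At the end a positive fraction of the vertices is still white, and the particles there are uniformly shuffled. We make no attempt to optimise the resulting constants.

\subsection{Model and main result}
Let $G=(V,E,(r_e)_{e\in E})$ be a connected graph on $n\ge2$ vertices with positive edge weights, and put $r_v:=\sum_{e\ni v}r_e$. Let $\lambda$ be the largest constant such that
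\[
\sum_{\{v,w\}\in E}r_{vw}(g(v)-g(w))^2\ge\lambda\sum_{v\in V}(g(v)-\bar g)^2\qquad\text{for all }g:V\to\mathbb R,
\]
where $\bar g$ is the average of $g$. Then $\trel=\trel(G):=1/\lambda$ is the relaxation time of the random walk that crosses $e$ at rate $r_e$.

Fix integers $p\ge2$ and $q\ge1$. Every vertex holds $q$ particles, and every particle has a type in $[p]=\{1,\dots,p\}$. One type may be read as empty space, so $p=2$ describes identical particles with at most $q$ per vertex. The state of a vertex is its vector of type counts, an element of $Q:=\{x\in\mathbb N_0^p:\sum_ax_a=q\}$. For $m\in\mathbb N_0^p$ with $\sum_am_a=qn$, the state space is
\[
\Omega_m:=\Big\{\xi\in Q^V:\ \sum_{v\in V}\xi(v)=m\Big\}.
\]

An \emph{$(\ell,B)$-interaction} is a family of functions $\Phi_A:Q^V\to[0,\infty)$, indexed by the sets $A\subseteq V$ with $1\le|A|\le\ell$, such that $\Phi_A$ depends only on the coordinates in $A$ and
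\[
\sum_{A\ni v}b_A\le B\quad\text{for all }v\in V,\qquad\text{where }b_A:=\max\Phi_A.
\]
We write $\Phi:=\sum_A\Phi_A$ and define the equilibrium distribution by
\[
\pi(\xi)\propto e^{\Phi(\xi)},\qquad\xi\in\Omega_m.
\]
Non-negativity is no restriction, since a constant can be added to each $\Phi_A$. The sets $A$ need not be related to the edges of $G$.

For a pair $e=\{v,w\}$ let $\pi_ef:=\pi(f\mid\xi(u),\,u\notin e)$. The \emph{Gibbs splitting process} $(\xi_t)_{t\ge0}$ has generator
\[
\mathcal Lf:=\sum_{e\in E}r_e(\pi_ef-f).
\]
Thus $e$ rings at rate $r_e$, and its particles are then divided afresh between its endpoints according to $\pi$. To count individual updates, as in \cite{PR}, multiply all times by $\sum_er_e$. With $D_e(f):=\pi[(f-\pi_ef)^2]$, the Dirichlet forms of this process and of its mean-field version are
\[
\cE_G(f):=\sum_{e\in E}r_eD_e(f),\qquad \cE_K(f):=\frac1n\sum_{\{v,w\}\subseteq V}D_{vw}(f).
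\]
The spectral gap $\gamma$ and the log-Sobolev constant $\alpha$ are the largest constants such that $\gamma\Var_\pi f\le\cE_G(f)$ and $\alpha\Ent_\pi f^2\le\cE_G(f)$ for all $f$. Here $\Ent_\pi f:=\pi(f\log f)-\pi(f)\log\pi(f)$. The mixing time $\tmix(\varepsilon)$ is the first time at which the law of $\xi_t$ is within total variation distance $\varepsilon$ of $\pi$ from every initial state.

For $F:Q^V\to\mathbb R$, let $\delta_v(F)$ be the largest change in $F$ caused by changing coordinate $v$, and put $\|F\|^2:=\sum_v\delta_v(F)^2$.

\begin{defn}[High temperature]
The interaction satisfies $\mathrm{HT}(\kappa)$ if, for every $t\in[0,1]$ and every product probability measure $\omega$ on $Q^V$, the probability measure $\mu\propto\omega e^{t\Phi}$ satisfies
\[
\mu\big(e^{F-\mu(F)}\big)\le e^{\kappa\|F\|^2}\qquad\text{for all }F:Q^V\to\mathbb R.
\]
\end{defn}

This condition involves neither the graph nor the conservation law. If $\Phi$ has only single-vertex terms, it holds with $\kappa=1/8$ by McDiarmid's inequality. This covers arbitrary site weights, for example beta-binomial splitting with a cap on wealth and a different real parameter at each vertex. It also holds, with a universal $\kappa$, under the Dobrushin-type condition $\max_v\sum_{A\ni v}(|A|-1)b_A\le1$ \cite{Kul}. Our main result is the following.

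\begin{theorem}[Gibbs splitting process mixing time bound]\label{T:main}
Fix $p,q,\ell,B,\kappa$ and $\rho>0$. There is a constant $C$ with the following property. For every connected weighted graph $G$, every $(\ell,B)$-interaction satisfying $\mathrm{HT}(\kappa)$, and every $m$ with $\min_am_a\ge\rho qn$,
\[
\frac1{C\,\trel}\le2\alpha\le\gamma\le\frac C{\trel},
\]
and for all $\varepsilon\in(0,1)$,
\[
\tmix(\varepsilon)\le C\,\trel\log(n/\varepsilon).
\]
\end{theorem}

The dependence on the graph comes from a comparison that needs no assumption on temperature or density.

\begin{theorem}[Comparison with the mean-field process]\label{T:comp}
Fix $p,q,\ell,B$. There is a constant $C$ such that for every connected weighted graph $G$, every $(\ell,B)$-interaction, every $m$ and every $f:\Omega_m\to\mathbb R$,
\[
\frac1{C\,\trel}\,\cE_K(f)\le\cE_G(f)\le C\max_vr_v\,\cE_K(f).
\]
\end{theorem}

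In particular, on bounded-degree expanders the local and mean-field dynamics have equivalent Dirichlet forms at every fixed temperature.

For $p=2$ and $q=1$, configurations can be written as spins $\sigma\in\{\pm1\}^V$ with a fixed sum. If $\pi(\sigma)\propto\exp(\frac12\langle\sigma,J\sigma\rangle+\langle h,\sigma\rangle)$ with $J$ symmetric, the process is heat-bath Kawasaki dynamics for the Ising model.

\begin{corollary}[Kawasaki dynamics]\label{C:ising}
Suppose that $|h_v|+\sum_w|J_{vw}|\le B$ for all $v$, and that each spin value occurs at least $\rho n$ times. Suppose also that one of the following holds for some $\chi\ge1$.
\begin{enumerate}[(a)]
\item All $J_{vw}$ are non-negative, and the unconditioned Ising model with couplings $J$ and zero field satisfies $\max_v\sum_w\E[\sigma_v\sigma_w]\le\chi$.
\item The eigenvalues of the quadratic form $J$, restricted to vectors with sum zero, lie in an interval of length $1-1/\chi$.
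\end{enumerate}
Then the conclusions of Theorem~\ref{T:main} hold on every $G$, with $C=C(B,\chi,\rho)$.
\end{corollary}

Case (a) contains the ferromagnet on any graph of maximum degree $d$ whenever $(d-1)\tanh\beta<1$. This range cannot be enlarged in general, since beyond it the mean-field dynamics can be exponentially slow \cite{KPPY}. By \cite{ABF}, case (a) also contains the ferromagnet on every subgraph of $\mathbb Z^d$ for all $\beta<\beta_c(\mathbb Z^d)$.

The factor $\log n$ in Theorem~\ref{T:main} is necessary in both of the following settings.

\begin{proposition}[Mixing time lower bounds]\label{P:lower}
In the setting of Theorem~\ref{T:main}, fix $\varepsilon\in(0,1)$.
\begin{enumerate}[(i)]
\item If the weighted graph $G$ is vertex-transitive and $\Phi(\xi)=\sum_v\varphi(\xi(v))$ for a single function $\varphi$, then $\tmix(\varepsilon)\ge\trel(\log n-C_\varepsilon)$.
\item Suppose $G$ has unit weights and degrees at most $d$, and $\pi$ can also be written using a $(2,B)$-interaction supported on the vertices and edges of $G$. Then $\tmix(\varepsilon)\ge c\log n-C_\varepsilon$.
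\end{enumerate}
The constants $c>0$ and $C_\varepsilon$ depend only on $\varepsilon$, the parameters in Theorem~\ref{T:main} and, in (ii), $d$.
\end{proposition}

For example, take the nearest-neighbour Ising model on a random $d$-regular graph, with $d\ge3$, $|\beta|<1/(4\sqrt{d-1})$ and magnetisation bounded away from $\pm1$. By Friedman's theorem \cite{Fri}, with high probability $\trel=\Theta(1)$ and case (b) applies. Kawasaki dynamics then has spectral gap and log-Sobolev constant of order one, and mixes in $\Theta(n\log n)$ updates.

\begin{remark}
The upper bound on the mixing time uses only the Dirichlet form. It therefore holds also for Metropolis rates, or for any reversible rates comparable to ours. Our constants depend on $q$ and $\rho$, so Theorem~\ref{T:main} does not cover vanishing densities or the uncapped process of \cite{PR}. We determine orders of magnitude and do not prove cutoff.
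\end{remark}

\subsection{Related work}
The mixing time of the exclusion process was bounded using chameleon processes by Morris \cite{Mor} on tori, and by Oliveira \cite{Oli} and Hermon and Pymar \cite{HP} on general graphs. Pymar and Rivera \cite{PR} adapted that method to multiple occupancy. Caputo, Liggett and Richthammer \cite{CLR} proved that the interchange process has exactly the spectral gap of one walk. Related gap estimates are known for zero-range processes \cite{HS}, binomial splitting \cite{QS} and stochastic exchange models \cite{KQS,CQS}. For uniform reshuffling, Chen et al.\ \cite{Tale} recently proved an $O(\trel\log n)$ mixing bound on all graphs. None of these results allows a Gibbs interaction between vertices.

For uniform equilibria, comparisons with the mean-field dynamics were developed by Alon and Kozma \cite{AK}, by Alon \cite{Alon}, and by Hermon, Kozma and Salez \cite{HKS}, who used them to prove cutoff for exclusion on tori. We need such a comparison as an input (Lemma~\ref{L:free}). We include a short proof, whose first step is taken from \cite{HKS}, and claim no novelty for this lemma. The paper \cite{HKS} also uses the trace of a random walk on a subset, there the set of vacant sites. We take the trace on a different set, chosen to remove the interaction.

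For interacting lattice gases in a box of side $L$, the spectral gap \cite{LY} and log-Sobolev constant \cite{Yau,CMR} are of order $L^{-2}$ under strong spatial mixing. These proofs use induction over the geometry of $\mathbb Z^d$. On other graphs, the mean-field dynamics was analysed in \cite{BBD,KPPY}. Passing from it to the local dynamics has required routing each long exchange along a path. This is costly on expanders, where typical distances are of order $\log n$ although $\trel$ is bounded.

In this way Bauerschmidt, Bodineau and Dagallier \cite{BBD} obtained mixing in $O(n\log^6n)$ steps on random regular graphs, for $\beta<1/(8\sqrt{d-1})$ and any magnetisation. They predicted that $n\log n$ is the true order. They also asked whether the logarithmic loss in the comparison can be removed (question 4 in their list). Theorem~\ref{T:comp} answers this question on all graphs, and Corollary~\ref{C:ising} confirms the prediction at positive density.

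The final state of our colouring is an Edwards--Sokal representation \cite{ES}. Running it in continuous time makes it a localisation scheme in the sense of Chen and Eldan \cite{CE}. The idea of reducing a log-Sobolev inequality to one on a simpler random subset, while controlling the entropy lost, comes from \cite{CLV,CE}.

\subsection{Road map}
We first reduce to one particle per vertex. When $q=1$ we write configurations as $\sigma\in[p]^V$, and we let $\sigma^{vw}$ be $\sigma$ with the entries at $v$ and $w$ swapped. Put
\[
\nabla_{vw}f(\sigma):=f(\sigma^{vw})-f(\sigma),\qquad T_{vw}(f):=\pi[(\nabla_{vw}f)^2].
\]
Define $\cT_G$ and $\cT_K$ like $\cE_G$ and $\cE_K$, with $T$ in place of $D$. Let $\tilde G$ be the graph on $V\times[q]$ in which $(v,i)$ and $(w,j)$ are joined with weight $r_{vw}$ whenever $\{v,w\}\in E$.

\begin{proposition}\label{P:lift}
We have $\trel(\tilde G)\le\trel(G)$. There is a $(q\ell,B+\log q!)$-interaction $\tilde\Phi$ on $[p]^{V\times[q]}$, with equilibrium $\tilde\pi$ at type counts $m$, such that:
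\begin{enumerate}[(i)]
\item counting the types in each set $\{v\}\times[q]$ maps $\tilde\pi$ to $\pi$;
\item for $f:\Omega_m\to\mathbb R$, viewed also as a function of the lifted configuration, $\cE_G(f)\asymp\cT_{\tilde G}(f)$ and $\cE_K(f)\asymp\cT_K(f)$, with constants depending only on $p,q,B$;
\item if $\Phi$ satisfies $\mathrm{HT}(\kappa)$, then $\tilde\Phi$ satisfies $\mathrm{HT}(q(\kappa+1))$.
\end{enumerate}
\end{proposition}

The next three propositions are all proved with the colouring.

\begin{proposition}\label{P:comp}
If $q=1$, then $\cT_K(f)\le C\trel\cT_G(f)$ and $\cT_G(f)\le C\max_vr_v\,\cT_K(f)$, with $C=C(p,\ell,B)$.
\end{proposition}

\begin{proposition}\label{P:lsi}
In the setting of Theorem~\ref{T:main} with $q=1$, we have $\Ent_\pi f\le C\,\cT_K(\sqrt f)$ for all $f\ge0$, with $C=C(p,\ell,B,\kappa,\rho)$.
\end{proposition}

For $g:V\to\mathbb R$ let $f_g(\xi):=\sum_vg(v)\xi_1(v)$, where $\xi_1(v)$ is the number of particles of type 1 at $v$.

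\begin{proposition}\label{P:var}
If $\min_am_a\ge\rho qn$, then $\Var_\pi f_g\ge c\sum_v(g(v)-\bar g)^2$, with $c=c(q,B,\rho)>0$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:comp}]
Theorem~\ref{T:comp} follows from Proposition~\ref{P:comp} for $(\tilde G,\tilde\Phi)$ together with Proposition~\ref{P:lift}. In the setting of Theorem~\ref{T:main}, Propositions~\ref{P:lift} and~\ref{P:lsi} and Theorem~\ref{T:comp} give
\[
\Ent_\pi f^2\le C\cE_K(f)\le C'\trel\,\cE_G(f).
\]
This is the lower bound on $\alpha$. For any reversible chain, $2\alpha\le\gamma$ and the relative entropy decays at rate at least $4\alpha$ \cite{DSC}. The initial relative entropy is at most $\log(1/\min\pi)\le n(B+\log|Q|)$, so Pinsker's inequality gives the bound on $\tmix$.

Finally, let $g$ be an eigenvector for $\lambda$ with $\bar g=0$ and $\sum_vg(v)^2=1$. An update of $\{v,w\}$ changes $f_g$ by at most $q|g(v)-g(w)|$, so $\cE_G(f_g)\le q^2\lambda$. Proposition~\ref{P:var} now gives $\gamma\le C\lambda$.
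\end{proof}

\subsection{Outline of the rest of the paper}
Section~\ref{S:props} proves Proposition~\ref{P:lift} and three facts about swaps. The colouring is defined in Section~\ref{S:colour} and used in Section~\ref{S:comp} to prove Proposition~\ref{P:comp}. Section~\ref{S:loss} contains the estimate that limits the entropy lost during the colouring, and Section~\ref{S:lsi} deduces Proposition~\ref{P:lsi}. Propositions~\ref{P:var} and~\ref{P:lower} are proved in Section~\ref{S:lower}, and Corollary~\ref{C:ising} in the appendix. The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on $G$, $n$ or $m$.

\section{Key properties of the Gibbs splitting process}\label{S:props}
We use throughout that changing $k$ coordinates changes $\Phi$ by at most $kB$.

\begin{proof}[Proof of Proposition~\ref{P:lift}]
If $q=1$ then $\tilde G=G$. If $q\ge2$, the Laplacian eigenvalues of $\tilde G$ are $q$ times those of $G$, together with the numbers $qr_v$. Testing the definition of $\lambda$ on the indicator of $v$ gives $r_v\ge\lambda/2$. Hence $\trel(\tilde G)\le\trel(G)$.

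Let $\xi$ denote the type counts of $\sigma\in[p]^{V\times[q]}$, and set
\[
\tilde\Phi(\sigma):=\Phi(\xi)+\sum_v\sum_a\log\big(\xi_a(v)!\big).
\]
This is an interaction with the stated parameters. Each $\xi$ has $\prod_v(q!/\prod_a\xi_a(v)!)$ preimages, which proves (i).

For (ii), fix $v\ne w$ and condition on $\xi$ outside $\{v,w\}$. At most $|Q|$ configurations remain, and their probabilities differ by a factor of at most $e^{2B}$. They are connected by exchanges of one particle at $v$ with one at $w$. So $D_{vw}(f)$ and $\sum_{i,j}T_{(v,i)(w,j)}(f)$ are both comparable to the expected squared oscillation of $f$ over these configurations. Swaps within $\{v\}\times[q]$ do not change $f$. Summing over pairs gives (ii).

For (iii), let $\tilde\mu\propto\tilde\omega e^{t\tilde\Phi}$ with $\tilde\omega$ a product measure. Under $\tilde\mu$, the law of $\xi$ is proportional to $\omega e^{t\Phi}$ for a product measure $\omega$. Given $\xi$, the restrictions of $\sigma$ to the sets $\{v\}\times[q]$ are independent, and the law of each depends only on $\xi(v)$. Given $F$, put $d_v:=\sum_i\delta_{(v,i)}(F)$, so that $\sum_vd_v^2\le q\|F\|^2$. The function $\bar F(\xi):=\tilde\mu(F\mid\xi)$ has a version with $\delta_v(\bar F)\le d_v$. Apply McDiarmid's inequality conditionally on $\xi$, and then $\mathrm{HT}(\kappa)$ to $\bar F$.
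\end{proof}

From here until Section~\ref{S:lower} we take $q=1$.

\begin{lemma}[Marginals]\label{L:marg}
For all $v\in V$ and $a\in[p]$, $\pi(\sigma_v=a)\ge e^{-2B}m_a/n$.
\end{lemma}
\begin{proof}
For $b\ne a$, swapping $v$ and $w$ is a bijection from the pairs $(\sigma,w)$ with $\sigma_v=b$, $\sigma_w=a$ to those with $\sigma_v=a$, $\sigma_w=b$. Hence $m_a\pi(\sigma_v=b)\le e^{2B}m_b\pi(\sigma_v=a)$. This also holds for $b=a$. Sum over $b$.
\end{proof}

Conditioning on some coordinates leaves a model of the same kind on the other vertices, so this lemma can be applied repeatedly. The next lemma is a crude multi-type version of the classical moving particle lemma (see \cite{LY,BBD}). We only need its cost to be polynomial in the length of the path.

\begin{lemma}[Long swaps]\label{L:path}
For any distinct vertices $v_0,\dots,v_k$,
\[
T_{v_0v_k}(f)\le C(p,B)\,(k+1)^{3p+1}\sum_{i=1}^kT_{v_{i-1}v_i}(f).
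\]
\end{lemma}
\begin{proof}
Call the pairs $\{v_{i-1},v_i\}$ \emph{links}. Suppose that $\sigma$ has at most $j$ different types on $v_1,\dots,v_{k-1}$. We claim that $\sigma^{v_0v_k}$ can be reached by swaps along links so that each link is used at most $2^j$ times, and the configuration before each swap differs from $\sigma$ in at most $3j$ places.

If $k=1$, a single swap suffices, and this covers $j=0$. Otherwise choose a type present in the interior of the path. Let $u_1,\dots,u_l$ be the interior vertices of that type, in order, and put $u_0=v_0$ and $u_{l+1}=v_k$. Perform the swaps
\[
(u_0u_1),\ (u_1u_2),\ \dots,\ (u_lu_{l+1}),\ (u_{l-1}u_l),\ \dots,\ (u_0u_1).
\]
Their product swaps $v_0$ and $v_k$. Since $u_1,\dots,u_l$ start with the same type, each intermediate configuration differs from $\sigma$ at most at $u_0$, $u_{l+1}$ and one other $u_i$. Strictly between consecutive $u_i$ there are at most $j-1$ types. So by induction each listed swap can be carried out along links, with at most $3(j-1)$ further differences. Each segment is used at most twice, and the claim follows.

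Take $j=p$. By the Cauchy--Schwarz inequality, $(\nabla_{v_0v_k}f(\sigma))^2$ is at most $2^pk$ times the sum of $(\nabla_ef(\sigma'))^2$ over the steps $(\sigma',e)$ of this sequence. For each step, $\pi(\sigma)\le e^{3pB}\pi(\sigma')$. A given step arises from at most $(p(k+1))^{3p}$ configurations $\sigma$, and at most $2^p$ times from each. Summing over $\sigma$ completes the proof.
\end{proof}

\begin{lemma}[No interaction]\label{L:free}
Let $S$ be a set of $N\ge2$ vertices with symmetric weights $c_{vw}\ge0$, whose Laplacian $\Delta$ has spectral gap at least $\lambda$. Let $u$ be the uniform distribution on the elements of $[p]^S$ with given type counts. Then
\[
\frac1N\sum_{\{v,w\}\subseteq S}u[(\nabla_{vw}f)^2]\le\frac{2\log(2p^2+4)}\lambda\sum_{\{v,w\}\subseteq S}c_{vw}\,u[(\nabla_{vw}f)^2].
\]
\end{lemma}
\begin{proof}
Let $\tau_{vw}$ be the swap operator on $\ell^2([p]^S)$. For a symmetric matrix $P$ put $H_P:=\sum_{\{v,w\}}P_{vw}(1-\tau_{vw})$. Let $\bar P$ have all entries $1/N$. With $\eta:=1/(2p^2+4)$ and $t:=\lambda^{-1}\log(1/\eta)$, it suffices to show that $H_{\bar P}\le2tH_c$.

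\underline{Step 1:} We show that $H_{e^{-t\Delta}}\le tH_c$, following \cite{HKS}. The octopus inequality \cite{CLR} states that for $o\in S$ and non-negative numbers $(x_w)_{w\ne o}$,
\[
\Big(\sum_{w\ne o}x_w\Big)\sum_{w\ne o}x_w(1-\tau_{ow})\ge\sum_{\{v,w\}\subseteq S\setminus\{o\}}x_vx_w(1-\tau_{vw}).
\]
Let $P$ be symmetric and stochastic. Take $x_w=P_{ow}$, add $P_{oo}\sum_{w\ne o}P_{ow}(1-\tau_{ow})$ to both sides, and sum over $o$. The result is $2H_P\ge H_{P^2}$. Apply this $k$ times starting from $P=I-2^{-k}t\Delta$, and let $k\to\infty$.

\underline{Step 2:} Let $R:=e^{-t\Delta}-\bar P$. It has zero row sums and $0\preceq R\preceq\eta I$. We show that $H_R\ge-j/4$ on functions supported on the configurations with exactly $j$ entries different from 1.

For operators $X_v$ acting on coordinate $v$, put $R[X]:=\sum_{v\ne w}R_{vw}X_v^*X_w$. Operators at different vertices commute, so $R[X]=R[X^*]$. Since $R_{vv}\ge0$ and $R\preceq\eta I$,
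\begin{equation}\label{e:RX}
R[X]\le\sum_{v,w}R_{vw}X_v^*X_w\le\eta\sum_vX_v^*X_v.
\end{equation}
Let $e_v^{ab}$ be the matrix units at $v$, and put $z_v:=1-e_v^{11}$. Then $\tau_{vw}=\sum_{a,b}(e_v^{ab})^*e_w^{ab}$, and $\sum_vz_v=j$ on the functions considered. Using the zero row sums,
\[
2H_R=-2\sum_vR_{vv}z_v-R[z]-\sum_{(a,b)\ne(1,1)}R[e^{ab}].
\]
If $b\ne1$ then $(e_v^{ab})^*e_v^{ab}=e_v^{bb}\le z_v$, and \eqref{e:RX} gives $R[e^{ab}]\le\eta j$. The same bound holds if $a\ne1$, by taking adjoints, and it holds for $R[z]$. Thus $2H_R\ge-(p^2+2)\eta j=-j/2$.

\underline{Step 3:} The operators $H_P$ come from the group algebra of the symmetric group of $S$. So it is enough to compare them on each irreducible representation occurring in $\ell^2([p]^S)$. These are indexed by partitions $k_1\ge\dots\ge k_p\ge0$ of $N$, and the one indexed by $k$ occurs among the functions on configurations with type counts $k$. On it, $\sum_{\{v,w\}}\tau_{vw}$ is the scalar $\sum_a\sum_{i\le k_a}(i-a)$ (see \cite{Dia} for these facts). This scalar is at most $N(k_1-1)/2$, so $H_{\bar P}\ge j/2$ with $j=N-k_1$. Step 2 now gives $H_R\ge-\frac12H_{\bar P}$, that is, $H_{e^{-t\Delta}}\ge\frac12H_{\bar P}$. Combine this with Step 1.
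\end{proof}

\section{An auxiliary process: the colouring}\label{S:colour}
Let $\Omega$ be either $\Omega_m$ or $[p]^V$, and sample $\sigma\in\Omega$ with probability proportional to $e^{\Phi(\sigma)}$. This configuration stays fixed while the colouring runs. Given $\sigma$, each set $A$ carries an independent Poisson clock of rate $\Phi_A(\sigma)$.

All vertices start white. Whenever the clock of $A$ rings, we colour the vertices of $A$ black and observe $\sigma_A$. Let $\cF_t$ be the information observed by time $t\in[0,1]$, and let $\pi_t$ be the conditional law of $\sigma$ given $\cF_t$. Write $S_t$ for the set of white vertices at time $t$, and $S:=S_1$.

\begin{lemma}\label{L:colour}
Put $\theta:=e^{-B}/(4\ell)$.
\begin{enumerate}[(i)]
\item The measure $\pi_t$ is proportional to $e^{(1-t)\Phi}$ on the elements of $\Omega$ that agree with $\sigma$ outside $S_t$. In particular, $\pi_1$ is uniform on its support.
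\item For any $v$ and $w$, $\PP(v,w\in S\mid\sigma)\ge e^{-2B}$.
\item For any $U\subseteq V$, $\PP\big(|U\cap S|\le\theta|U|\bigm|\sigma\big)\le e^{-\theta|U|}$.
\end{enumerate}
Part (iii) requires the bound $\sum_{A\ni v}b_A\le B$ only for $v\in U$.
\end{lemma}
\begin{proof}
Given $\sigma$, the density for observing rings of $A_1,\dots,A_k$ at specified times, and no other ring by time $t$, is $e^{-t\Phi(\sigma)}\prod_i\Phi_{A_i}(\sigma)$. The product depends only on observed coordinates, so Bayes' formula gives (i).

The clocks of the sets containing a given vertex have total rate at most $B$. This gives (ii), and also $\PP(v\in S\mid\sigma)\ge e^{-B}$.

For (iii) we use Finner's inequality \cite{Fin}: if $Z_v\ge0$ are functions of independent variables, and each variable enters at most $\ell$ of these functions, then $\E\prod_vZ_v\le\prod_v(\E Z_v^\ell)^{1/\ell}$. Take $Z_v=\exp(-\mathbf 1_{\{v\in S\}})$ for $v\in U$. Then
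\[
\E\big[e^{-|U\cap S|}\bigm|\sigma\big]\le\big(1-e^{-B}/2\big)^{|U|/\ell}\le e^{-2\theta|U|},
\]
and (iii) follows from Markov's inequality.
\end{proof}

\section{Proof of Proposition~\ref{P:comp}}\label{S:comp}
We want to apply Lemma~\ref{L:free} on the white set. The subgraph it induces may be disconnected, so we join white vertices by random walk excursions through black ones. This does not reduce the spectral gap. It is also cheap, because an excursion typically visits a bounded number of distinct vertices, whatever the diameter of $G$.

Give a walk $x=(x_0,\dots,x_j)$ in $G$ the weight
\[
\wt(x):=\prod_{i=0}^{j-1}r_{x_ix_{i+1}}\Big/\prod_{i=1}^{j-1}r_{x_i}.
\]
Let $\mathcal W$ be the set of walks whose endpoints are distinct and are not visited in between. Write $L(x)$ for the number of distinct vertices of $x$.

\begin{lemma}\label{L:walks}
For each $e\in E$ and $L\ge2$, the walks $x\in\mathcal W$ that traverse $e$ and have $L(x)=L$ have total weight at most $2L^2r_e$.
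\end{lemma}
\begin{proof}
Cut $x$ at its first traversal of $e$, which has one of two orientations. This leaves two walks, each read outwards from an endpoint of $e$. The weight of $x$ is $r_e$ times the product of the probabilities that the discrete-time random walk follows these two walks.

Each of the two walks has at most $L$ distinct vertices and stops at its first visit to its last vertex. For a given starting point and a given number of distinct vertices, no such walk is a proper initial segment of another, so their probabilities sum to at most one. Each of the two walks therefore contributes a factor of at most $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:comp}]
For distinct $v,w\in S$, let $c^S_{vw}$ be the total weight of the walks from $v$ to $w$ with all interior vertices outside $S$. These are the conductances of the trace of the network on $S$. As is standard, the energy of $g:S\to\mathbb R$ for these conductances equals the energy in $G$ of its harmonic extension $\hat g$. Hence
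\[
\sum_{\{v,w\}\subseteq S}c^S_{vw}(g(v)-g(w))^2\ge\lambda\min_{y\in\mathbb R}\sum_{v\in V}(\hat g(v)-y)^2\ge\lambda\min_{y\in\mathbb R}\sum_{v\in S}(g(v)-y)^2.
\]
So the trace has spectral gap at least $\lambda$, for every $S$ with $|S|\ge2$.

Run the colouring with $\Omega=\Omega_m$. We use Lemma~\ref{L:colour}(ii), and then Lemma~\ref{L:free} conditionally on $\cF_1$, which is allowed by Lemma~\ref{L:colour}(i). Since $|S|\le n$, this gives
\begin{equation}\label{e:white}
e^{-2B}\cT_K(f)\le\E\Big[\frac1n\sum_{\{v,w\}\subseteq S}(\nabla_{vw}f)^2\Big]\le\frac C\lambda\,\E\Big[\sum_{\{v,w\}\subseteq S}c^S_{vw}(\nabla_{vw}f)^2\Big].
\end{equation}

Now condition on $\sigma$ instead. Every walk contributing to $c^S$ belongs to $\mathcal W$. By Lemma~\ref{L:colour}(iii), the interior of $x\in\mathcal W$ is entirely black with conditional probability at most $e^{-\theta(L(x)-2)}$. Writing $x_{\mathrm{end}}$ for the last vertex of $x$, the final expectation in \eqref{e:white} is therefore at most
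\[
\sum_{x\in\mathcal W}\wt(x)\,e^{-\theta(L(x)-2)}\,T_{x_0x_{\mathrm{end}}}(f).
\]
The loop erasure of $x$ has at most $L(x)$ vertices and uses only edges of $x$. Applying Lemma~\ref{L:path} to it, and then Lemma~\ref{L:walks}, we bound this sum by
\[
C\sum_{e\in E}r_eT_e(f)\sum_{L\ge2}L^{3p+3}e^{-\theta L}\le C'\,\cT_G(f).
\]
This proves the first inequality.

For the second, Lemma~\ref{L:path} with $k=2$ gives $T_{vw}\le C(T_{vu}+T_{uw})$ for every $u\in V$, where $T_{uu}:=0$. Average over $u$, multiply by $r_{vw}$ and sum over the edges.
\end{proof}

\section{Expected loss of entropy at a ring}\label{S:loss}
The entropy lost when a clock rings is governed by the marginals of $\pi_t$ on the sets $A$. We bound their total contribution by showing that the concentration in $\mathrm{HT}(\kappa)$ survives conditioning on the type counts.

Throughout this section we assume $\mathrm{HT}(\kappa)$ and fix $\delta>0$. Constants may depend on $p,\ell,B,\kappa,\delta$. Let $s\in[0,1]$, let $U\subseteq V$ have $N$ elements, and fix the configuration outside $U$. Write $M=(M_a)_{a\in[p]}$ for the type counts in $U$. Let $k$ be a possible value of $M$ with $\min_ak_a\ge\delta N$. Define $\hat\pi$ to be the probability measure on $[p]^U$ proportional to $e^{s\Phi}\mathbf 1_{\{M=k\}}$. We assume that $N$ exceeds a sufficiently large constant $N_0$.

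Consider functions $F=\sum_AF_A$, where $|A|\le\ell$ and $F_A$ depends only on $\sigma_{A\cap U}$. Put
\[
d_v:=\sum_{A\ni v}\osc F_A,\qquad [F]^2:=\sum_{v\in U}d_v^2,
\]
where $\osc$ is the maximum minus the minimum. Note that $\|F\|\le[F]$.

\begin{lemma}\label{L:conc}
There is a constant $\kappa'$ such that $\hat\pi(e^{F-\hat\pi(F)})\le e^{\kappa'[F]^2}$ for all such $F$.
\end{lemma}
\begin{proof}
As $k$ lies in the relative interior of the convex hull of the values of $M$, there is $h\in\mathbb R^p$ such that the measure $\mu\propto e^{s\Phi+\langle h,M\rangle}$ on $[p]^U$ has $\mu(M)=k$. Changing one coordinate shows that $\mu(\sigma_v=a)\ge e^{h_a-h_b-B}\mu(\sigma_v=b)$. Summing over $v$ gives $h_a-h_b\le B+\log(1/\delta)$. Thus $\mu$ comes from an $(\ell,B')$-interaction with $B':=2B+\log(1/\delta)$, and $\hat\pi=\mu(\cdot\mid M=k)$.

Let $\mu_F\propto e^F\mu$. We claim that
\begin{equation}\label{e:local}
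\mu(M=k)\ge cN^{-(p-1)/2},\qquad\mu_F(M=k)\le CN^{-(p-1)/2}\quad\text{if }[F]^2\le N/2.
\end{equation}
To prove this, run the colouring on $\Omega=[p]^U$ for $\mu$ or for $\mu_F$, after adding constants so that each interaction term has minimum zero. Given $\cF_1$, the white coordinates are independent and uniform on $[p]$. So $M$ is a shifted multinomial vector with $|S|$ trials.

If $[F]^2\le N/2$, at least half of the vertices have $d_v\le1$. Lemma~\ref{L:colour}(iii), applied to these vertices with $B'+1$ in place of $B$, shows that $|S|\ge cN$ with probability at least $1-e^{-cN}$. The largest atom of the multinomial law is at most $C|S|^{-(p-1)/2}$. This proves the second bound in \eqref{e:local}.

For the first bound, $\mathrm{HT}(\kappa)$ applies to $\mu$, with $\omega$ taken to be deterministic outside $U$. Hence $\Var_\mu M_a\le2\kappa N$, and the same bound holds for the variance of $\E[M_a\mid\cF_1]$. By Chebyshev's inequality, with probability at least $1/2$ we have both $|S|\ge cN$ and $|\E[M\mid\cF_1]-k|\le C\sqrt N$. On this event, Stirling's formula gives $\PP(M=k\mid\cF_1)\ge cN^{-(p-1)/2}$ for $N\ge N_0$. This completes the proof of \eqref{e:local}.

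We now write
\[
\hat\pi\big(e^{F-\mu(F)}\big)=\mu\big(e^{F-\mu(F)}\big)\,\frac{\mu_F(M=k)}{\mu(M=k)}.
\]
If $[F]^2\le N/2$, the ratio is at most $C$. Otherwise it is at most $CN^{(p-1)/2}\le C'e^{[F]^2}$. In both cases $\mathrm{HT}(\kappa)$ gives
\[
\hat\pi\big(e^{F-\mu(F)}\big)\le Ce^{(\kappa+1)[F]^2}.
\]
This holds for every real multiple of $F$. So under $\hat\pi$, the variable $F-\mu(F)$ has sub-Gaussian norm at most $C[F]$. The stated bound for the centred variable follows; see \cite[Proposition 2.5.2 and Lemma 2.6.8]{Ver}.
\end{proof}

\begin{proposition}\label{P:subadd}
For every $f>0$,
\[
\sum_Ab_A\Ent_{\hat\pi}\big(\hat\pi(f\mid\sigma_A)\big)\le C\Ent_{\hat\pi}f.
\]
\end{proposition}
\begin{proof}
We may assume that $\nu:=f\hat\pi$ is a probability measure. Let $x_A$ be the total variation distance between the laws of $\sigma_A$ under $\nu$ and $\hat\pi$. Choose an event $E_A$, depending only on $\sigma_{A\cap U}$, with $\nu(E_A)-\hat\pi(E_A)=x_A$.

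By repeated use of Lemma~\ref{L:marg}, every value of $\sigma_{A\cap U}$ has $\hat\pi$-probability at least $(e^{-2B}\delta/2)^\ell$ once $\delta N\ge2\ell$. Relative entropy is at most the $\chi^2$-divergence, so
\[
\Ent_{\hat\pi}\big(\hat\pi(f\mid\sigma_A)\big)\le Cx_A^2.
\]

It remains to bound $X:=\sum_Ab_Ax_A^2$. For $y>0$ let $F:=y\sum_Ab_Ax_A\mathbf 1_{E_A}$. By the Cauchy--Schwarz inequality,
\[
[F]^2\le y^2\sum_v\Big(\sum_{A\ni v}b_Ax_A\Big)^2\le y^2B\ell X.
\]
The variational formula for entropy and Lemma~\ref{L:conc} give
\[
yX=\nu(F)-\hat\pi(F)\le\Ent_{\hat\pi}f+\kappa'y^2B\ell X.
\]
Taking $y=1/(2\kappa'B\ell)$ yields $X\le4\kappa'B\ell\Ent_{\hat\pi}f$.
\end{proof}

\section{Proof of Proposition~\ref{P:lsi}}\label{S:lsi}
We use the log-Sobolev inequality for the multislice, due to Salez \cite{Sal} and, for $p=2$, to Lee and Yau \cite{LeeYau}. It states that if $u$ is uniform on the elements of $[p]^N$ with type counts $k_1,\dots,k_p\ge1$, then
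\begin{equation}\label{e:slice}
\Ent_uf\le C\log\Big(\frac N{\min_ak_a}\Big)\,\frac1N\sum_{\{v,w\}}u\big[(\nabla_{vw}\sqrt f)^2\big]
\end{equation}
for a universal constant $C$.

\begin{proof}[Proof of Proposition~\ref{P:lsi}]
The density of $\pi$ with respect to the uniform measure on $\Omega_m$ lies between $e^{-Bn}$ and $e^{Bn}$. For bounded $n$ the result thus follows from \eqref{e:slice} by the Holley--Stroock perturbation argument. So assume that $n$ is large, and that $f>0$ and $\pi(f)=1$.

Run the colouring with $\Omega=\Omega_m$, and put
\[
\psi(t):=\E[\Ent_{\pi_t}f],\qquad\phi(x,y):=x\log(x/y)-x+y\ge0.
\]
Then $\psi(0)=\Ent_\pi f$. Let $\delta:=\theta\rho$, and let $\mathcal G_t$ be the event that every type occurs at least $\delta n$ times in $S_t$. This event belongs to $\cF_t$, because the total type counts are fixed. Lemma~\ref{L:colour}(iii), applied to the set of vertices of each type, gives $\PP(\mathcal G_t^c\mid\sigma)\le pe^{-\delta n}$. Since $\Ent_{\pi_t}f=\min_{y>0}\pi_t(\phi(f,y))$, it follows that
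\begin{equation}\label{e:bad}
\E\big[\mathbf 1_{\mathcal G_t^c}\Ent_{\pi_t}f\big]\le\E\big[\mathbf 1_{\mathcal G_t^c}\,\phi(f(\sigma),1)\big]\le pe^{-\delta n}\psi(0).
\end{equation}

We first show that $\psi(1)$ is a fixed fraction of $\psi(0)$. The process $Y_t:=\pi_t(f)$ is a bounded martingale of finite variation, and $\psi(t)=\psi(0)-\E[Y_t\log Y_t]$. Given $\cF_t$, the clock of $A$ rings and reveals the value $\zeta\in[p]^A$ at rate $\Phi_A(\zeta)\pi_t(\sigma_A=\zeta)$. The martingale then jumps to $\pi_t(f\mid\sigma_A=\zeta)$. By It\^o's formula for such martingales,
\begin{align*}
-\psi'(t)&=\E\sum_A\sum_\zeta\Phi_A(\zeta)\,\pi_t(\sigma_A=\zeta)\,\phi\big(\pi_t(f\mid\sigma_A=\zeta),Y_t\big)\\
&\le\E\sum_Ab_A\Ent_{\pi_t}\big(\pi_t(f\mid\sigma_A)\big).
\end{align*}
On $\mathcal G_t$, Lemma~\ref{L:colour}(i) shows that Proposition~\ref{P:subadd} applies to $\pi_t$, with $U=S_t$ and $s=1-t$. On $\mathcal G_t^c$, the last sum is at most $Bn\Ent_{\pi_t}f$, since $\sum_Ab_A\le Bn$. Using \eqref{e:bad}, we obtain
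\[
-\psi'(t)\le C\psi(t)+Bpne^{-\delta n}\psi(0).
\]
Integrating over $[0,1]$ gives, for large $n$,
\begin{equation}\label{e:keep}
\psi(1)\ge\big(e^{-C}-Bpne^{-\delta n}\big)\psi(0)\ge c\,\psi(0).
\end{equation}

At time 1 the measure $\pi_1$ is uniform. On $\mathcal G_1$ we can apply \eqref{e:slice} with $\delta n\le\min_ak_a\le N\le n$. Enlarging the sum to all pairs in $V$, and using \eqref{e:bad} once more, we get
\[
\psi(1)\le C\,\cT_K(\sqrt f)+pe^{-\delta n}\psi(0).
\]
Together with \eqref{e:keep}, this proves the proposition.
\end{proof}

\section{Lower bounds}\label{S:lower}
We now allow general $q$ again.

\begin{proof}[Proof of Proposition~\ref{P:var}]
By Proposition~\ref{P:lift}(i), with $\tilde g(v,i):=g(v)$, we may assume that $q=1$. Run the colouring with $\Omega=\Omega_m$. Given $\cF_1$, the white vertices of type 1 form a uniform subset of $S$ of some known size $k$. If $N=|S|\ge2$, the variance formula for sampling without replacement gives
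\[
\Var_{\pi_1}f_g=\frac{k(N-k)}{N(N-1)}\cdot\frac1N\sum_{\{v,w\}\subseteq S}(g(v)-g(w))^2.
\]
The first factor equals $\pi_1(\sigma_v=1,\sigma_w\ne1)$ for any distinct $v,w\in S$. Fixing an order within each pair, we deduce that
\[
\Var_\pi f_g\ge\E\Var_{\pi_1}f_g\ge\frac1n\sum_{\{v,w\}\subseteq V}(g(v)-g(w))^2\,\PP(v,w\in S,\ \sigma_v=1,\ \sigma_w=2).
\]
By Lemmas~\ref{L:marg} and~\ref{L:colour}(ii), each of these probabilities is at least $e^{-6B}\rho^2$. Finally, $\frac1n\sum_{\{v,w\}}(g(v)-g(w))^2=\sum_v(g(v)-\bar g)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lower}]
Write $P_t$ for the semigroup. Suppose $\pi(F)=0$ and $\xi_0=\xi$. By Chebyshev's inequality, the total variation distance to equilibrium at time $t$ is at least
\begin{equation}\label{e:cheb}
1-\frac{4\big(\Var F(\xi_t)+\Var_\pi F\big)}{(P_tF(\xi))^2}.
\end{equation}

(i) We use Wilson's method \cite{Wil}. By transitivity, the coordinates of a standard Gaussian vector in the $\lambda$-eigenspace all have the same variance. Comparing its expected $\ell^1$ and $\ell^2$ norms yields an eigenvector $g$ with $\sum_vg(v)^2=1$ and $\sum_v|g(v)|\ge\sqrt n/2$.

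Let $y:=\operatorname{sgn}g$. The vector with entries $m_1/n+\frac12q\rho(y(v)-\bar y)$ lies in $[0,q]^V$ and has sum $m_1$. It is therefore a convex combination of possible values of $\xi_1$. As $\bar g=0$, some $\xi\in\Omega_m$ has $f_g(\xi)\ge\rho\sqrt n/4$.

Updates are symmetric in the two endpoints of the edge, so $\mathcal Lf_g=-\frac\lambda2f_g$. The martingale $e^{-\lambda(t-s)/2}f_g(\xi_s)$ accumulates variance at rate at most $q^2\lambda e^{-\lambda(t-s)}$. Hence $\Var f_g(\xi_t)\le q^2$, and letting $t\to\infty$ gives $\Var_\pi f_g\le q^2$. So \eqref{e:cheb} is at least $1-Ce^{\lambda t}/n$, which proves (i).

(ii) Let $F_v:=\xi_1(v)-\pi(\xi_1(v))$. Proposition~\ref{P:var} gives $\pi(F_v^2)\ge c$, while $\cE_G(F_v)\le dq^2$. Jensen's inequality for the spectral measure of $F_v$ yields $\pi[(P_tF_v)^2]\ge ce^{-Ct}$. Thus there is $\xi\in\Omega_m$ such that the vector $y_v:=P_tF_v(\xi)$ has $|y|^2\ge cne^{-Ct}$.

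Set $F:=\sum_vy_vF_v/|y|$. Then $P_tF(\xi)=|y|$, $\|F\|\le q$ and $\cE_K(F)\le q^2$. Theorem~\ref{T:main} on the complete graph with weights $1/n$ gives $\Var_\pi F\le C$.

To bound the variance at time $t$, use the nearest-neighbour interaction to define the process on all of $Q^V$. Couple two copies with the same rings, using the same outcome whenever they agree within distance one of the ringing edge. A new disagreement at $w$ then requires an edge at $w$ to ring while there is a disagreement within distance two of $w$. So the vector $x$ of disagreement probabilities satisfies $x'\le d\,\Gamma x$, where $\Gamma_{vw}$ is the indicator that $v$ and $w$ are within distance two. It follows that
\[
\delta_v(P_sF)\le\sum_w(e^{sd\Gamma})_{vw}\delta_w(F),\qquad\text{and hence}\qquad\|P_sF\|\le qe^{Cs}.
\]
The martingale $P_{t-s}F(\xi_s)$ accumulates variance at rate at most $2d\|P_{t-s}F\|^2$. Therefore $\Var F(\xi_t)\le Ce^{Ct}$, and \eqref{e:cheb} is at least $1-Ce^{Ct}/n$. This proves (ii).
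\end{proof}

\appendix
\section{Proof of Corollary~\ref{C:ising}}
Let $\mu_{t,h}\propto\exp(\frac t2\langle\sigma,J\sigma\rangle+\langle h,\sigma\rangle)$ on $\{\pm1\}^V$. We verify the high-temperature condition by the Gaussian localisation used in \cite{EKZ,CE,BD}.

\begin{lemma}\label{L:cov}
Suppose that $J$ has operator norm at most $b$. Suppose also that the covariance matrix of $\mu_{t,h}$ has operator norm at most $\chi$, for all $t\in[0,1]$ and $h\in\mathbb R^V$. Then the Ising interaction satisfies $\mathrm{HT}(\kappa)$ with $\kappa=\kappa(b,\chi)$.
\end{lemma}
\begin{proof}
Every measure in the definition of $\mathrm{HT}$ is a limit of measures $\mu_{t,h}$. Adding $bI$ to $J$ does not change these, so assume that $0\preceq J\preceq2bI$.

Sample $\sigma\sim\mu_{t,h}$ and observe $y_s:=sJ\sigma+J^{1/2}W_s$ for $s\le t$, where $W$ is an independent standard Brownian motion. The conditional law of $\sigma$ at time $s$ is $\mu_{t-s,h+y_s}$, which is a product measure when $s=t$. The conditional mean $Y_s$ of a function $F$ is a continuous martingale. Its quadratic variation grows at rate
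\[
|J^{1/2}\Cov_s(F,\sigma)|^2\le2b\chi\Var_sF,
\]
where the subscript refers to the conditional law.

Put $v(t):=\sup_h\Var_{\mu_{t,h}}F$. The Efron--Stein inequality gives $v(0)\le\|F\|^2/4$. The law of total variance gives $v(t)\le v(0)+2b\chi\int_0^tv$. Hence $v\le e^{2b\chi}\|F\|^2/4$ on $[0,1]$, and the total quadratic variation of $Y$ is at most $C\|F\|^2$. So $\E e^{Y_t-Y_0}\le e^{C\|F\|^2/2}$. McDiarmid's inequality for the final product measure completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ising}]
After adding constants, the Ising Hamiltonian is a $(2,2B)$-interaction, and $J$ has operator norm at most $B$.

In case (a), Ding, Song and Sun \cite{DSS} proved that the covariance of $\sigma_v$ and $\sigma_w$ under $\mu_{t,h}$ is at most $\mu_{t,0}(\sigma_v\sigma_w)$ for every $h$. This covariance is non-negative by the FKG inequality, and $\mu_{t,0}(\sigma_v\sigma_w)\le\mu_{1,0}(\sigma_v\sigma_w)$ by Griffiths' inequality. The covariance matrix therefore has norm at most $\chi$.

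In case (b), let $\Pi$ be the orthogonal projection onto vectors with sum zero, and let $a$ be the least eigenvalue of the restricted form. The average spin $\bar\sigma$ is constant on $\Omega_m$. So $\pi$, and hence the process, is unchanged if we replace $(J,h)$ by
\[
J':=\Pi(J-aI)\Pi,\qquad h':=h+\bar\sigma J\mathbf 1.
\]
Here $\sum_w|J'_{vw}|\le8B$, $|h'_v|\le B$ and $0\preceq J'\preceq(1-1/\chi)I$. For such couplings and any field, the Poincar\'e inequality of Eldan, Koehler and Zeitouni \cite{EKZ} states that
\[
\Var F\le\chi\sum_v\E\Var(F\mid\sigma_w,\,w\ne v).
\]
It applies equally to $tJ'$ for $t\in[0,1]$. Taking $F$ linear shows that the covariance matrices for $tJ'$ have norm at most $\chi$.

In both cases the result follows from Lemma~\ref{L:cov} and Theorem~\ref{T:main}.
\end{proof}

\end{document}
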